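\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Condition}[Theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\prob}{\mathbb P}
\newcommand{\vep}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\RG}{\mathcal R}
\newcommand{\X}{\mathcal X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Js}{J^{\rm sk}}
\newcommand{\ca}{\operatorname{cap}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Critical exponents and scaling limit of long-range branched polymers below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study branched polymers in $\R^d$, $d\le3$, whose monomers are hard spheres and whose bonds have weight $|x|^{-d-\alpha}$. The upper critical dimension is $4\alpha$, and we take $d=(4-\vep)\alpha$ with $\vep>0$ small. For the sufficiently spread-out model we prove that the susceptibility and the critical cluster tail obey pure power laws. They are governed by an exponent $\gamma=\frac12+\frac3{26}\vep+o(\vep)$ that does not depend on the microscopic details of the model. All $k$-point functions have scaling limits, and a large critical polymer converges to a universal random measure that differs from the scaling limit of branching random walk. The proof shows that an exact renormalization map forgets its initial condition. We control the derivative of this map in total variation, using only finitely many orders of perturbation theory.
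\end{abstract}

\section{Introduction and results}

A critical Galton--Watson tree with finite offspring variance reaches generation $n$ with probability of order $1/n$ \cite{Kol}, and has at least $n$ vertices with probability of order $n^{-1/2}$ \cite{Ott}. Much of the theory of critical phenomena in high dimensions shows that these laws, and the super-Brownian scaling limit behind them, are unaffected by self-interaction. For spread-out lattice trees above eight dimensions this was done in \cite{HS,DS,Hol}. Van der Hofstad and Holmes \cite{HH} then derived the survival asymptotics and convergence to super-Brownian motion from three inputs: convergence of the $r$-point functions, a cluster tail bound of order $n^{-1/2}$, and self-repellence. They proposed percolation and long-range models as the next cases. The scaling limit and the one-arm asymptotics of high-dimensional percolation have since been found \cite{BH,CCFK}.

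All of these results identify an interacting model with a branching process. Below the upper critical dimension the interaction should persist at all scales. One still expects power laws and a scaling limit, independent of microscopic details, but with new exponents \cite{LI,PS}. In this paper we prove this picture for a model of self-avoiding trees. Following Fisher, Ma and Nickel \cite{FMN}, we use long-range bonds to make the distance to the upper critical dimension a small parameter.

We work with the hard-sphere version of lattice trees, as in \cite{BI}. Let
\[
d\in\{1,2,3\},\qquad 0<\vep\le\tfrac12,\qquad \alpha=\frac d{4-\vep}\in\big(\tfrac14,\tfrac67\big].
\]
A critical branching random walk with $\alpha$-stable steps has dimension $2\alpha$, so $4\alpha$ is the critical dimension for its self-intersections. Our choice gives $d<4\alpha$.

\begin{Condition}[Long-range bonds]\label{cond-D}
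The function $D\colon\R^d\to[0,1]$ is measurable and even, and $D(x)=|x|^{-d-\alpha}$ for $|x|\ge1$.
\end{Condition}

A \emph{polymer} of size $|T|=n$ is a tree $T$ on $\{1,\dots,n\}$ together with points $x_1=0,x_2,\dots,x_n\in\R^d$, such that the open balls of diameter $1/L$ around these points are disjoint. The parameter $L$ spreads out the bonds relative to the monomers. For $z>0$, let $W_z$ be the measure on polymers with density
\[
\frac{z^n}{(n-1)!}\prod_{ij\in T}D(x_i-x_j)\,dx_2\cdots dx_n .
\]
Let $\rho(z)$ be its total mass and $z_c$ the radius of convergence of $\rho$. The \emph{susceptibility} is $\chi(z)=W_z[|T|]$. When $\rho(z_c)<\infty$, we put $\prob=W_{z_c}/\rho(z_c)$. For $k\ge2$, the \emph{$k$-point function} is the measure
\[
G_{k,z}=W_z\Big[\sum_{i_2,\dots,i_k}\delta_{(x_{i_2},\dots,x_{i_k})}\Big].
\]
Our first result gives the critical exponents.

\begin{Theorem}\label{thm-exp}
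There is an $\vep_0>0$ such that for $\vep\le\vep_0$ there are $\gamma=\gamma(d,\vep)$ and $L_0=L_0(d,\vep)$ with the following property. For every $L\ge L_0$ and every $D$ satisfying Condition~\ref{cond-D}, we have $\rho(z_c)<\infty$, and there are $A_1,A_2\in(0,\infty)$ such that
\[
\chi(z)\sim A_1(z_c-z)^{-\gamma}\quad(z\uparrow z_c),\qquad
\prob(|T|\ge n)\sim A_2\,n^{-(1-\gamma)}\quad(n\to\infty).
\]
As $\vep\downarrow0$,
\begin{equation}\label{gamma}
\gamma=\frac12+\frac3{26}\,\vep+o(\vep).
\end{equation}
\end{Theorem}

The mean-field value is $\gamma=1/2$. In particular, the cluster tail bound assumed in \cite{HH} fails here. Our second result gives the scaling limit.

\begin{Theorem}\label{thm-limit}
In the setting of Theorem~\ref{thm-exp}, put $d_f=\alpha/\gamma$.

(a) There is a length $r(z)\sim A_3(z_c-z)^{-1/d_f}$ such that, for every $k\ge2$, the measure
\[
\chi(z)^{-1}(1-z/z_c)^{k-2}\,G_{k,z}\big(r(z)\,\cdot\,\big)
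\]
converges in total variation as $z\uparrow z_c$.

(b) There is an $A_4\in(0,\infty)$ such that, under $\prob(\,\cdot\mid|T|\ge n)$, the measure
\[
\frac1n\sum_{i}\delta_{x_i/(A_4n^{1/d_f})}
\]
converges in distribution, in the weak topology, to a random finite measure $\X$ on $\R^d$. With positive probability $\X$ is not concentrated at the origin.

The limits in (a) and (b) depend only on $d$ and $\vep$.
\end{Theorem}

The total mass of $\X$ exceeds $y\ge1$ with probability $y^{\gamma-1}$. For the occupation measure of a super-stable process the corresponding probability is $y^{-1/2}$. Thus $\X$ is a different object.

\paragraph{Earlier work.}
Brydges and Imbrie \cite{BI} computed the counting exponent of short-range hard-sphere polymers in two and three dimensions, through the dimensional reduction predicted in \cite{PS}; see also \cite{KW}. That method rests on an exact identity, and it does not give a scaling limit of the polymer. For long-range $\varphi^4$ theory, a non-Gaussian fixed point and a trajectory leading to it were constructed in \cite{BMS,Abd}; see \cite{GMR} for a fermionic model. For long-range $O(n)$ models and weakly self-avoiding walk, Slade \cite{Sla} bounded the susceptibility between two powers whose exponents agree to first order in $\vep$, and \cite{LSW} treats the critical two-point function. Hutchcroft \cite{Hut} has developed a non-perturbative theory of critical long-range percolation. We know of no earlier proof that a non-mean-field exponent exists for long-range trees.

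\paragraph{Method.}
We cut a polymer into \emph{blocks} at the long bonds of the subtree spanned by a sparse set of marked vertices. Two nearby blocks intersect with a small probability $g$, and a block on the next scale is a self-avoiding tree of blocks. A second-order calculation shows that $g$ settles near a multiple of $\vep$. This bounds the exponents, but it does not show that they exist.

For existence we interpolate between two microscopic models and differentiate. The derivative is a signed measure on one, two or three blocks. When it involves fewer than three, we replace it by two terms: one whose blocks are invisible to all others, and one that includes a further block that it meets. The invisible terms are handled by random walk estimates. Terms with three blocks contract by power counting and are never expanded further. So the perturbation series is never summed.

Several ingredients are borrowed. Coarse graining by bond length is central in \cite{Hut}, and comparing a near-critical model with chains of subcritical clusters is central in \cite{DMPS,BR}. The marks are a ghost field in the sense of \cite{AB}. Condition~\ref{cond-adm} below is modeled on the criterion of \cite{KP}. Extracting the expanding and marginal parts of a perturbation and contracting the rest is the standard scheme of rigorous renormalization \cite{BMS,Sla}. We pass from moments to weak convergence as in \cite{HP,HH}.

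\paragraph{What is not covered.}
We use the continuum so that rescaling maps the class of models to itself, and we do not treat trees on $\mathbb Z^d$. We also do not keep track of tree distances, so the survival probability in the intrinsic metric remains open.

\bigskip
Section~\ref{sec-weak} defines the renormalization map and proves bounds that it preserves. Section~\ref{sec-flow} identifies the flow of $g$, and Section~\ref{sec-contr} shows that the map forgets its initial condition. The two theorems are proved in Section~\ref{sec-proof}.

\section{Coarse graining and weak bounds}\label{sec-weak}

\paragraph{Blocks.}
Fix a smooth radial probability density $\eta$ supported in $\{1\le|x|\le2\}$. Put $\eta_\lambda=\lambda^{-d}\eta(\cdot/\lambda)$ and
\[
J_r=\int_r^\infty\eta_\lambda\,\alpha\lambda^{-\alpha-1}\,d\lambda,\qquad J=J_1 .
\]
The kernel $J_r$ has mass $r^{-\alpha}$ and vanishes for $|x|<r$. It is at most a fixed constant times $|x|^{-d-\alpha}$, with equality for $|x|\ge2r$. We multiply $D$ by this constant, which only rescales $z$ and $W_z$. Then, for $r\ge1$, the kernel $D-J_r$ is non-negative and supported in $\{|x|\le2r\}$. We write $\la x\ra=|x|^{1/10}$. This function is subadditive, and $\int J\la x\ra^2dx<\infty$.

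A \emph{block} $b$ consists of a finite union of open balls, its \emph{trace}, and a list of $k=k(b)\ge2$ points, its \emph{marks}. It also remembers how it was built. Let $\Delta(b)$ be the diameter of the marks and $o(b)$ their barycenter. Let $U(b,b')$ be $1$ if the traces meet and $0$ otherwise.

A \emph{system} is a translation-invariant measure $\nu=\sum_{k\ge2}\nu_k/k!$ on blocks, where $\nu_k$ lives on blocks with $k$ marks and is symmetric in them. For a translation-invariant measure, square brackets denote integration with the first mark pinned at the origin, and dilations act on the pinned measure. We write $|\nu_k|=\nu_k[1]$, and call $\nu$ \emph{normalized} if
\begin{equation}\label{norm}
|\nu_2|=\tfrac12,\qquad|\nu_3|=\tfrac18 .
\end{equation}

The polymer defines systems $\nu^{r,z,c}$ as follows. Start from $W_z$, mark vertex $1$ and any $k-1$ further vertices (repetitions are allowed), and replace $D$ by $D-J_r$ on the subtree spanned by the marks. Then shrink space by a factor $r$ and multiply by $r^{-\alpha}c^{k-2}$.

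\paragraph{The renormalization map.}
Let $\Lambda>1$ and $M=\Lambda^\alpha$, so that $\Lambda^d=M^{4-\vep}$ and $\Lambda\ge M^{7/6}$. The kernel $\Js=J-J_\Lambda$ has mass $p=1-1/M$.

A \emph{big block} $B$ is a finite family of blocks, its \emph{sub-blocks}, joined into a tree by \emph{bonds} between their marks. Each mark lies in at most one bond. Each remaining mark is either \emph{external} or a \emph{ghost}, and at least two are external. A mark of a sub-block \emph{points outward} if it is external or if there is an external mark beyond its bond. The \emph{skeleton} consists of the bonds with external marks on both sides and the sub-blocks with at least two outward marks.

Given $t,c>0$, the \emph{free weight} of $B$ is the product of
\begin{itemize}
\item a factor $\nu$ for each of the $N$ sub-blocks, and the symmetry factor $1/N!$;
\item $\Js$ for each skeleton bond, $J$ for each other bond, and $t$ for each ghost;
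\item $M^{-1}c^{k-2}$, where $k$ is the number of external marks.
\end{itemize}
Multiply this by $\prod(1-U)$ over all pairs of sub-blocks. Regard $B$ as a block whose trace is the union of the traces and whose marks are the external marks in random order. Shrinking space by $\Lambda$ then gives a system $\nu^+=\RG_{\Lambda,t,c}\nu$. A superscript $+$ always refers to this system.

\begin{Lemma}\label{lem-exact}
We have $\RG_{\Lambda,t,c}\,\nu^{r,z,c'}=\nu^{r\Lambda,\,ze^{tc'},\,cc'}$. For any system,
\[
\RG_{\Lambda',t',c'}\RG_{\Lambda,t,c}=\RG_{\Lambda\Lambda',\,t+ct',\,cc'} .
\]
\end{Lemma}

\begin{proof}
Expand $e^{tc'|T|}$ as a sum over ghost marks on the vertices of $T$. On the subtree spanned by the external marks and the ghosts, split each kernel into $D-J_r$ and the rest. The rest is $J_r-J_{r\Lambda}$ on the subtree spanned by the external marks, and $J_r$ elsewhere. Cut the bonds that carry the rest, and mark their ends. Each piece has at least two marks, and these span its part of the subtree. So the pieces are the sub-blocks of a big block, and the construction is reversible. The factors $c'$ match because in a tree of blocks $\sum_b(k(b)-2)$ is the number of unbonded marks minus $2$. The second identity follows in the same way, by splitting the ghosts into two kinds and cutting at the longest class of bonds.
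\end{proof}

\paragraph{Admissible systems.}
Let $\pi_1,\pi_2,\pi_3$ be the images, under forgetting everything but the marks, of
\[
\nu,\qquad-U_{12}\,\nu^{\otimes2},\qquad(U_{12}U_{13}+U_{12}U_{23}+U_{13}U_{23}-U_{12}U_{13}U_{23})\,\nu^{\otimes3}.
\]
Put $\Phi(s)=\pi_1[s^k]$ and $\U(s,s')=-\pi_2[s^k(s')^{k'}]$. Define $s_c$, the vertex factor $Y$ and the \emph{coupling constant} $g$ by
\[
\Phi''(s_c)=1,\qquad Y=\Phi'''(s_c),\qquad g=Y^2\,\partial_s\partial_{s'}\U(s_c,s_c).
\]

A \emph{killing function} is a function $V$ from blocks to $[0,1]$, for example $V_b=U(b,\cdot)$. We attach to each block two translation-invariant labels $\sigma(b),R(b)\ge1$, which do not depend on the order of the marks. With $\vartheta=7/4$ and a small $\kappa>0$, we put
\[
\omega(b)=\vartheta^{k}e^{\kappa\Delta(b)+\kappa\sigma(b)},\qquad\omega^\flat(b)=1.7^{\,k}e^{\kappa\Delta(b)/2}.
\]
Integrating over all positions of $b$, we define
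\begin{gather*}
\ca(V)=g^{-1}\!\int\nu(db)\,\omega(b)V(b),\qquad
\ca^0(V)=g^{-1}\!\int\nu(db)\,ks_c^{k-1}V(b),\\
\ca^*(V,o)=g^{-1}\!\int\nu(db)\,\omega(b)\big(R(b)+\la o(b)-o\ra\big)V(b).
\end{gather*}

\begin{Condition}[Admissibility]\label{cond-adm}
(a) $s_c\in[1.4,1.6]$ and $Y\in[\frac12,2]$.\\
(b) $\nu[\omega]\le K$, and $\ca(V_b)\le K\sigma(b)$ for all $b$.\\
(c) $\nu[\omega R]\le K_1$, and $\ca^*(V_b,o(b))\le K_2R(b)$ for all $b$.
\end{Condition}

Constants $C_0$ depend only on $d$. Constants $C$ and $O(\cdot)$ may also depend on $K$, and on $K_1,K_2$ where we say so, but never on $M$. Constants $C_M$ and $O_M(\cdot)$ may depend on all of these. We always take $M$ large, and then $\vep$ and $g$ small in terms of $M$. In particular $\Lambda^{-d}\le2M^{-4}$.

\paragraph{The free model.}
Let $\nu$ be admissible. We parametrize $t$ and $c$ by $\mu,\zeta\in[0.99,1.01]$ through
\[
\Phi''(s)=1-\mu/M,\qquad t=s-\Phi'(s),\qquad c=\zeta/(YM^2).
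\]
Then $s=s_c-O(1/M)$ and $t>0$. Expand the products $\prod(1-U)$ in $\Phi^+$ and $\U^+$ as sums over sets of pairs of sub-blocks. The \emph{rank} of such a set is the number of edges in a spanning forest of it. Let $\Phi_n$ and $\U_n$ be the contributions of rank $n$. A term of rank one has one factor $\pi_2$. A term of rank two has two disjoint factors $\pi_2$, or one factor $\pi_3$.

Put $\tilde\sigma(b)=\ca^0(V_b)+M^{-1/4}\sigma(b)$. The \emph{tilted weight} of a big block is its free weight multiplied by
\begin{itemize}
\item $1.8$ for each external mark, and $e^{\kappa\tilde\sigma(b)/M^2}$ for each sub-block;
\item $e^{\kappa|x|/\Lambda}$ for each skeleton bond $x$, and $e^{\kappa\Delta(b)/\Lambda}$ for each skeleton sub-block.
\end{itemize}
Let $q(b_1,\dots,b_n)$ be the tilted weight of all big blocks that contain translates of $b_1,\dots,b_n$ as distinguished sub-blocks. Here we leave out the factors $\nu$ and $e^{\kappa\tilde\sigma/M^2}$ of the $b_i$ themselves, so $q$ depends only on their marks.

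\begin{Lemma}\label{lem-free}
If $\kappa$ is small in terms of $d$, the following hold.

(i) For $|f|\le1.8$, and also after differentiation in $\mu$ or $\zeta$,
\[
\Phi_0'(f)=\zeta^{-1}\Big(1+\mu-\sqrt{(1+\mu)^2-2\zeta f}\Big)+O(1/M).
\]

(ii) The vertex factor and coupling constant computed from $(\Phi_0,\U_1)$ are exactly $cM^2Y$ and $M^\vep g$.

(iii) The total tilted weight is at most $C_0$. Moreover,
\[
q(b)\le C_0M^2ks_c^{k-1}+CM\omega^\flat(b),\qquad q(b_1,\dots,b_n)\le C_nM^{2n}\prod_i\omega^\flat(b_i).
\]
The part of $q(b)$ in which $b$ lies in the skeleton is at most $CM\omega^\flat(b)$.
\end{Lemma}

\begin{proof}
The total weight attached to a mark that does not point outward is the least solution of $s=t+\Phi'(s)$, which is our $s$. Give weight $cf$ to each external mark, and let $u$ be the weight attached to an outward mark of a skeleton sub-block. Then
\begin{equation}\label{u}
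u=cf+p\big(\Phi'(s+u)-\Phi'(s)\big),\qquad\Phi_0'(f)=(Mc)^{-1}\big(\Phi'(s+u)-\Phi'(s)\big).
\end{equation}
With $u=\psi/(YM)$, the first equation reads $(1+\mu)\psi-\psi^2/2=\zeta f+O(1/M)$. Its discriminant stays away from zero, and (i) follows.

Put $S=s+u$. By \eqref{u}, $\Phi_0''=M^{-1}\Phi''(S)/(1-p\Phi''(S))$. This equals $1$ exactly when $S=s_c$. At that point $du/df=cM$ and $\Phi_0'''=cM^2Y$. A distinguished sub-block with $k$ marks is completed to a big block with weight $(Mc^2)^{-1}q_k(f)$, where
\begin{equation}\label{q}
q_k=\big(S^k-s^k-ks^{k-1}u\big)+ks^{k-1}h,\qquad h=\frac{\Phi'(S)-\Phi'(s)-\Phi''(s)u}{1-\Phi''(s)} .
\end{equation}
The first term puts the sub-block in the skeleton. In the second, a chain of sub-blocks leads from it to the skeleton. At $S=s_c$ we have $dh/du=1$, so $q_k'=cMks_c^{k-1}$. The relative position of two big blocks is integrated in the new units, and hence
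\[
\U_1(f,f')=-\Lambda^{-d}(Mc^2)^{-2}\,\pi_2[q_k(f)q_{k'}(f')].
\]
At the critical point the mixed derivative of $\U_1$ is therefore $\Lambda^{-d}c^{-2}$ times that of $\U$. This proves (ii).

For (iii), the definition of $g$ gives $\nu[ks_c^{k-1}\tilde\sigma]=Y^{-2}+O(M^{-1/4})$. So the tilt of the sub-blocks raises $\Phi'(s)$ by at most $C_0\kappa M^{-2}$, and higher derivatives by $O(M^{-2})$. It raises $s$ by at most $C_0\kappa/M$. The spatial tilt raises $p$ by at most $C_0\kappa/M$, because $\alpha\le6/7$. It raises the derivatives of $\Phi$ on the skeleton by $O(1/\Lambda)=o(1/M)$. Thus the coefficients of the quadratic equation for $\psi$ change by at most $C_0\kappa$. For small $\kappa$ the tilted sums converge, with $u,h\le C_0/M$. The bounds on the total weight and on $q(b)$ now follow from \eqref{u} and \eqref{q}.

The same argument applies after we add to the tilted measure an atom of mass $\kappa/(nM^2\omega^\flat(b_i))$ at each $b_i$. All coefficients in the expansion in these masses are non-negative, which gives the bound on $q(b_1,\dots,b_n)$.
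\end{proof}

Consider a sum over a bounded number of sub-blocks and at most one bond $x$ of a big block. Suppose that the summand is a product of powers of $k,\Delta,\sigma$, at most one factor $R$, and possibly $\la x\ra$. We call this a \emph{crude sum}. By Lemma~\ref{lem-free}(iii), its tilted integral is at most $C_M$. Powers of $N$ are crude sums. If $b$ is a sub-block of $B$, then $\la o(b)-o(B)\ra$ is bounded by a crude sum.

\begin{Lemma}\label{lem-loop}
For $|f|,|f'|\le\vartheta$,
\[
\Phi^+=\Phi_0+\Phi_1+O_M(g^2),\qquad\U^+=\U_1+\U_2+O_M(g^3),
\]
where $\Phi_1,\U_1=O_M(g)$ and $\U_2=O_M(g^2)$.
\end{Lemma}

\begin{proof}
Call two sub-blocks whose traces meet a \emph{link}. We first bound the weight of one or two big blocks carrying a forest of $n\le3$ links. In the case of two big blocks we assume that some link joins them.

Add the links one at a time. If a link closes a cycle, that cycle contains a bond. Delete this bond and bound its kernel by its supremum. The remaining bonds and the links form a tree, so their displacements can be integrated independently. Lemma~\ref{lem-free}(iii) bounds the sum over everything except the ends of the links. We integrate those by removing the leaves of the forest one at a time, using Condition~\ref{cond-adm}(b). The result is at most $C_Mg^n$, also in the presence of a power of $N$.

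The remainder for $\Phi^+$ vanishes unless the links have rank at least two. The remainder for $\U^+$ vanishes unless they have rank at least three and one of them joins the two big blocks. Pointwise, both remainders are at most $CN^4$. The bound just proved completes the argument.
\end{proof}

\paragraph{Admissibility is preserved.}
We start with the polymer itself.

\begin{Lemma}\label{lem-init}
There is an $r_0$ depending only on $d$ such that, for large $L$ and $r\in[r_0,2r_0]$, the system $\nu^{r,z,c}$ is normalized for a unique pair $(z,c)$. Take two such normalized systems, with parameters $(D,L,r)$ and $(D',L',r')$, where $L\le L'\le2L$. Every convex combination of them is admissible, with constants depending only on $d$, and has $g\asymp L^{-d}$.
\end{Lemma}

\begin{proof}
Rescale $z$ so that $D$ has mass one. The long part of $D$ then has mass $1/M$, where $M\asymp r^\alpha$. Without the hard core, the rooted trees have weight $\rho=ze^{\rho}$. Equation \eqref{u} then holds with $\rho(e^u-1)$ in place of $\Phi'(s+u)-\Phi'(s)$. The proof of Lemma~\ref{lem-free} applies with $\rho=1-\mu/M$ and $Y=1$, and with a tilt $e^{\kappa c}$ for each vertex.

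So for large $r_0$ we can achieve \eqref{norm}, and then $\Phi''(f)$ is close to $(4-2f)^{-1/2}$. For this last function $s_c=3/2$ and $Y=1$. As $L\to\infty$ the hard core disappears by dominated convergence. This gives normalization and (a), also for convex combinations. Uniqueness holds because $|\nu_2|$ is strictly increasing in $z$ and does not depend on $c$.

Take $\sigma=1+c|T|$ and $R=\sum_i(1+\la x_i-o\ra)$. The tilted bounds control $\nu[\omega R]$. The set of translations that make two polymers $T,T'$ meet has volume between $L^{-d}/C_0$ and $C_0L^{-d}|T||T'|$. Bounding $U$ by a sum over pairs of balls gives (b) and (c).
\end{proof}

\begin{Proposition}\label{prop-step}
We can choose $K$, then any large $M$, and then $K_1$ and $K_2$, such that the following holds. If $\nu$ is admissible and $\vep$ and $g$ are small, there is a unique pair $(t,c)$ for which $\nu^+$ is normalized. The system $\nu^+$ is admissible with the same constants, and $g^+=M^\vep g+O_M(g^2)$.
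\end{Proposition}

\begin{proof}
By Lemmas~\ref{lem-free}(i) and \ref{lem-loop},
\begin{equation}\label{jac}
\big(|\nu_2^+|,|\nu_3^+|\big)=\big((1+\mu)^{-1},\,\zeta(1+\mu)^{-3}\big)+O(1/M)+O_M(g).
\end{equation}
This also holds after differentiation in $\mu$ or $\zeta$, because we are dealing with convergent power series in $t$ and $c$. So \eqref{norm} has a solution near $\mu=\zeta=1$, which is unique by monotonicity. Part (a) follows as in Lemma~\ref{lem-init}. The formula for $g^+$ follows from Lemmas~\ref{lem-free}(ii) and \ref{lem-loop}.

In the rest of the proof, $C_M$ does not depend on $K_1$ or $K_2$. Measuring distances before shrinking, we define
\begin{align*}
\sigma(B)&=1+M^{-2}\sum_{b\in B}\tilde\sigma(b),\\
R(B)&=1+\sum_{b\in B}\Big(\sigma(b)\big(1+\la o(b)-o(B)\ra\big)+M^{-2}\Lambda^{-1/20}R(b)\Big).
\end{align*}
Then $\omega^+\nu^+$ is at most $e^\kappa$ times the tilted weight, so $\nu^+[\omega^+]\le C_0$.

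For a killing function $V$, put $V^\sharp(B)=1-\prod_{b\in B}(1-V(b))\le\sum_{b\in B}V(b)$. The bound on $q(b)$, together with the volume factor $\Lambda^{-d}$, gives
\begin{equation}\label{cap}
\ca^+(V^\sharp)\le M^{-2}\big(C_0\ca^0(V)+CM^{-1}\ca(V)\big).
\end{equation}
Since $V_B\le\sum_{b\in B}V_b^\sharp$, we get $\ca^+(V_B)\le C_0M^{-2}\sum_b\tilde\sigma(b)\le C_0\sigma(B)$. We fix $K$ larger than these constants $C_0$ and those of Lemma~\ref{lem-init}. This proves (b).

For (c), we use the bound on $q(b)$ for the terms containing $R(b)$ and treat the others as crude sums. This gives $\nu^+[\omega^+R]\le C_M+C\Lambda^{-1/20}K_1$, which is at most $K_1$ if $K_1\ge2C_M$. Next write $\la o(B)-o\ra\le\la o(B)-o(b)\ra+\la o(b)-o\ra$ for the sub-block $b$ on which $V$ acts. The same two estimates give
\begin{equation}\label{capstar}
\ca^{*+}(V^\sharp,o)\le C_MK_1\ca(V)+CM^{-2}\Lambda^{-1/10}\ca^*(V,o).
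\end{equation}
Apply this to each $V_b$ with $o=o(B)$, and use
\begin{equation}\label{shift}
\ca^*(V_b,o)\le K_2R(b)+K\sigma(b)\la o(b)-o\ra .
\end{equation}
Summing over $b\in B$ gives $\ca^{*+}(V_B,o(B))\le K_2R(B)$ once $K_2$ is large in terms of $M$ and $K_1$.
\end{proof}

From now on $(t,c)$ is always the normalizing pair. By Lemma~\ref{lem-exact} and uniqueness, $N$ normalized steps of size $M$ form one normalized step of size $M^N$.

\section{Identifying the coupling constant}\label{sec-flow}

In this section the constants $C$ and $O(\cdot)$ may depend on $K_1$ and $K_2$. The step size $M$ is any large number, and need not be the one used to choose $K_1,K_2$.

For a translation-invariant signed measure $\mm$ on $n$ lists of marks, let $\|\mm\|$ be the integral against $|\mm|$ of $\prod_{i\le n}\vartheta^{k_i}e^{\kappa\Delta_i}$. When $n=2$ we include the further factor $1+\la o_1-o_2\ra$. Admissibility gives $\|\pi_2\|\le Cg$ and $\|\pi_3\|\le Cg^2$. For $n=2$ put $g(\mm)=-Y^2\mm[kk's_c^{k+k'-2}]$, so that $g(\pi_2)=g$.

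Let $\nu_k^S=\sum_lS^l\nu_{k+l}/l!$, where we keep only the first $k$ marks. We regard $\nu_2^S$ as the even measure of the difference of the two marks. Its mass is $\Phi''(S)$. Write $\hat J(\xi)=1-\mathsf a|\xi|^\alpha+O(|\xi|^2)$, where $\mathsf a>0$, and put
\[
\beta=\frac{|\mathbb S^{d-1}|}{(2\pi)^d\,\mathsf a^4\alpha}.
\]

\begin{Proposition}\label{prop-loop}
For admissible $\nu$,
\begin{align}
g^+&=M^\vep g+Q(\pi_2,\pi_2)+Q_3(\pi_3)+O_M(g^3),\label{gflow}\\
Y^+&=cM^2Y\big(1-3\beta g\log M+O(g)+O_M(g^2)\big).\label{Yflow}
\end{align}
Here $Q$ is a symmetric bilinear form and $Q_3$ is a linear form. Both are determined by $\pi_1$, $t$ and $M$, and
\[
Q(\mm,\mm')=-\tfrac{13}2\beta\log M\;g(\mm)g(\mm')+O(\|\mm\|\|\mm'\|),\qquad Q_3(\mm)=O(\|\mm\|).
\]
\end{Proposition}

\begin{proof}
The coupling constant is a function $\mathcal G(\Phi,\U)$. It is linear in $\U$, and analytic in $\Phi$ for the supremum norm on the disc of radius $\vartheta$. By Lemma~\ref{lem-loop},
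\[
g^+=\mathcal G(\Phi_0,\U_1)+\big\{d_\Phi\mathcal G(\Phi_0,\U_1)\Phi_1+\mathcal G(\Phi_0,\U_2)\big\}+O_M(g^3).
\]
The first term is $M^\vep g$. The expression in braces defines $Q$ and $Q_3$. Each term of $\Phi_1$ or $\U_2$ has exactly one loop, formed by bonds and by the factors $\pi_2$ or $\pi_3$. We replace these factors by general measures $\mm,\mm'$, and split each kernel $J$ on the loop as $\Js+J_\Lambda$.

\emph{Loops with a long bond.} Suppose that the loop contains a factor $J_\Lambda$. We delete the first one, using $\|J_\Lambda\|_\infty\le C\Lambda^{-d}\|J_\Lambda\|_1$. By Lemma~\ref{lem-free}(iii), these terms contribute at most $C\Lambda^{-d}M^4\|\mm\|\le C\|\mm\|$ to $\Phi_1$. In $\U_2$ they contribute at most $C\Lambda^{-2d}M^8\|\mm\|\|\mm'\|$, or $C\Lambda^{-2d}M^6\|\mm\|$ in the case of three lists. Since also $\U_1=O(\|\mm'\|)$, all of these fit in the error terms.

\emph{Loops of short bonds.} The kernel $\Js$ is allowed both on and off the skeleton. So the sub-blocks on a loop of such bonds can be merged into one composite block, or into one composite pair if the loop visits both big blocks. Each composite block has at least two marks left. These terms are thus the first variation of $(\Phi_0,\U_1)$ when $(\Phi,\U)$ is changed to $(\Phi+\mathcal E,\U+\mathcal F)$, where $\mathcal E$ and $\mathcal F$ are the generating functions of the composites. Lemma~\ref{lem-free}(ii) is an algebraic identity, so we may differentiate it. It remains to compute the first variation of $Y$ and $g$.

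A chain of short bonds, in which unused marks have weight $S$, has Fourier transform
\[
P_S=\frac{\widehat{\Js}}{1-\widehat{\Js}\,\hat\nu_2^S},\qquad\text{and}\qquad\partial_SP_S=P_S^2\,\partial_S\hat\nu_2^S .
\]
Choose one mark in each list of $\mm$, and give weights $S$ and $S'$ to the other marks. Let $\hat\mm_{S,S'}$ be the Fourier transform of the displacement between the chosen marks. Then
\begin{align*}
\mathcal E(S)&=\frac12\int\hat\mm_{S,S}(\xi)P_S(\xi)\frac{d\xi}{(2\pi)^d},\\
\mathcal F(S,S')&=-\frac12\int\hat\mm_{S,S'}(\xi)\hat\mm'_{S,S'}(-\xi)P_S(\xi)P_{S'}(\xi)\frac{d\xi}{(2\pi)^d}+\cdots .
\end{align*}
The displayed part of $\mathcal F$ has two links between the big blocks. There are two omitted kinds of terms. In the first, the loop lies in one big block and passes through the sub-block that is linked to the other big block. It has two factors $P$, both with the same argument. In the second, a measure on three lists has two of them in the same big block, and there is one factor $P$.

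We evaluate at $S=S'=s_c$. The definition of $\Js$ gives $1-|\widehat{\Js}(\xi)|\ge(M^{-1}+\min(|\xi|^\alpha,1))/C$ and $|\widehat{\Js}(\xi)|\le C(1+|\xi|)^{-d-1}$. For $|\xi|\le1$ we also have
\begin{gather*}
1-\widehat{\Js}\hat\nu_2^{s_c}=\mathsf a|\xi|^\alpha+O(M^{-1}+|\xi|),\qquad\partial_S\hat\nu_2^S=Y+O(|\xi|),\\
\hat\mm_{s_c,s_c}=-Y^{-2}g(\mm)+O(\|\mm\|\la\xi\ra).
\end{gather*}
Since $3\alpha<d$, integrals with at most three factors $P$ are bounded uniformly in $M$. With four factors, the region $|\xi|<1/\Lambda$ contributes $O(M^4\Lambda^{-d})=O(1)$. The main term is
\[
\int_{1/\Lambda<|\xi|<1}(\mathsf a|\xi|^\alpha)^{-4}\frac{d\xi}{(2\pi)^d}=\beta\,\frac{M^\vep-1}\vep=\beta\log M+O(1).
\]
Each derivative in $S$ or $S'$ adds at most one factor $P$. Therefore $\mathcal E''(s_c)=O(\|\mm\|)$, and the omitted parts of $\mathcal F$ contribute only to the errors. Further,
\begin{align*}
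\mathcal E'''(s_c)&=-3Yg(\mm)\,\beta\log M+O(\|\mm\|),\\
Y^2\partial_S\partial_{S'}\mathcal F(s_c,s_c)&=-\tfrac12g(\mm)g(\mm')\,\beta\log M+O(\|\mm\|\|\mm'\|).
\end{align*}
The point $s_c$ moves by $-\mathcal E''(s_c)/Y=O(\|\mm\|)$. This gives \eqref{Yflow}. Since $g$ contains $Y^2$, the coefficient in $Q$ is $-2\cdot3-\frac12=-\frac{13}2$.
\end{proof}

Fix $M$ as in Proposition~\ref{prop-step}. Let $\nu^{(0)}$ be a system as in Lemma~\ref{lem-init}, and let $\nu^{(j)}$ be its image after $j$ normalized steps.

\begin{Lemma}\label{lem-g}
Let $N$ be large, then $\vep$ small, and then $L$ large. Then every $\nu^{(j)}$ is admissible, and $g_j\le C\vep$. There is a $j_0$, uniform over the initial systems with a given $L$, such that
\begin{equation}\label{gstar}
\tfrac{13}2\beta g_j=\vep\big(1+O(1/N)\big)\qquad(j\ge j_0).
\end{equation}
\end{Lemma}

\begin{proof}
Put $h_j=13\beta g_j/(2\vep)$ and $M_1=M^N$. As long as $h_j\le3$, the next $N$ steps are allowed, and they change $h_j$ by a factor $1+O_{M_1}(\vep)$. By \eqref{gflow} with step size $M_1$,
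\[
h_{j+N}=h_j\Big(1+\vep\log M_1\,\big(1-h_j+O(1/N)\big)\Big).
\]
For large $L$ we have $h_0\le1$, and $h_0\asymp L^{-d}/\vep$. So $h_j\le2$ for all $j$. The sequence grows geometrically until it is within $O(1/N)$ of $1$, and it stays there.
\end{proof}

\section{Forgetting the microscopic model}\label{sec-contr}

Let $\nu^{(0)}$ depend linearly on $\tau\in[0,1]$, interpolating between the two systems in Lemma~\ref{lem-init}. A dot denotes the derivative in $\tau$. We show that the derivative of $\nu^{(j)}$ decays exponentially in $j$, in a suitable sense.

\paragraph{Insertions.}
Let $Z_N$ be the image of $\prod_{i<j}(1-U_{ij})\,\nu^{\otimes N}$ on lists of marks. The measures $Z_N^+$ are sums of integrals of the measures $Z_N$, so it suffices to describe $\dot Z_N$.

An \emph{insertion of order $n$} is a translation-invariant signed measure $\iota$ on tuples that consist of $n$ lists of marks and a killing function $V$. We define a measure $\iota*Z_N$ on $N$ lists by placing the $n$ lists in all possible ways in $n$ of the $N$ positions. The other positions are filled with ordinary blocks $b_i$, with weight
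\[
\prod_i\nu(db_i)\big(1-V(b_i)\big)\prod_{i<j}(1-U_{ij}).
\]
A family of insertions \emph{represents the derivative} if $\dot Z_N$ is the sum of the measures $\iota*Z_N$ for every $N$. For $j=0$ one insertion suffices, namely $\dot\nu(db)$ with $V=V_b$.

We call $\iota$ \emph{invisible} if $V=0$, and write $\bar\iota$ for $\iota$ with $V$ replaced by $0$. Consider the identity
\[
\prod_i(1-V(b_i))=1-\sum_i\int_0^1V(b_i)\prod_{l\ne i}\big(1-\lambda V(b_l)\big)\,d\lambda .
\]
It shows that
\begin{equation}\label{open}
\iota*Z_N=\bar\iota*Z_N+\iota^{\rm op}*Z_N .
\end{equation}
Here $\iota^{\rm op}$ has order $n+1$. It is the measure $-\iota\otimes V(b)\nu(db)\,d\lambda$, whose last list is that of $b$ and whose killing function is $1-(1-\lambda V)(1-V_b)$.

By \eqref{open}, any representation with orders at most three can be put in \emph{normal form} $(\iota_1,\iota_2,\iota_3)$. This means that $\iota_n$ has order $n$, that $\iota_1$ and $\iota_2$ are invisible, and that $\iota_2$ is symmetric. Taking $N=1,2,3$ shows that
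\begin{equation}\label{dotpi}
\dot\pi_1=\iota_1,\qquad\dot\pi_2=2\iota_2,\qquad\dot\pi_3=\text{the sum of the six permutations of }\bar\iota_3 .
\end{equation}

The \emph{reach} of a tuple is $\mathsf R=\max_i\la o_i-o_1\ra+\ca^*(V,o_1)$. For $l=1,2,3$ put
\[
\|\iota\|_l=g^{1-n}\,|\iota|\Big[\prod_{i\le n}\vartheta^{k_i}e^{\kappa\Delta_i}\cdot e^{l\kappa\ca(V)/(3K)}(1+\delta\mathsf R)\Big],
\]
where $\delta=\delta(M)>0$ is chosen below. We measure a normal form by
\[
a_1=\|\iota_1\|,\qquad a_2=g^{-1}\|\iota_2\|,\qquad a_3=\|\iota_3\|_1,\qquad a=a_1+a_2+a_3 .
\]
By \eqref{dotpi},
\begin{equation}\label{dotg}
\dot g=2g(\iota_2)+O(ga_1).
\end{equation}

\begin{Lemma}\label{lem-open}
For $l=1,2$ we have $\|\iota^{\rm op}\|_l\le C_M\|\iota\|_{l+1}$.
\end{Lemma}

\begin{proof}
Adding $b$ raises the capacity by at most $K\sigma(b)$. By \eqref{shift}, it raises the reach by at most $C_M\sigma(b)(R(b)+\la o(b)-o_1\ra)$. Since $l\le2$, the new exponential factors and the factor $\sigma(b)$ are together at most $C\omega(b)$. Integrating against $V(b)\nu(db)$ gives at most $C_Mg(1+\ca(V))(1+\delta\mathsf R)$. The step from $l$ to $l+1$ absorbs the factor $1+\ca(V)$.
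\end{proof}

\paragraph{One step.}
Differentiate the series for $Z_N^+$, first at fixed $t$ and $c$. The lists of an insertion $\iota$ then take the place of sub-blocks. The big blocks that contain them, in order of first appearance, form an insertion for $\nu^+$. Its killing function $V^+$ is given by
\[
1-V^+=(1-V^\sharp)\prod_b(1-V_b^\sharp),
\]
where $b$ runs over the ordinary sub-blocks of these big blocks. Let $\iota^{\rm sep}$ be the part in which the lists lie in different big blocks, and let $\iota^{\rm mer}$ be the rest, which has lower order. Let $\iota^{\rm free}$ be the invisible insertion obtained like $\iota^{\rm sep}$, but with all factors $1-U$ and $1-V$ omitted.

\begin{Lemma}\label{lem-embed}
If $\delta$ is small in terms of $M,K_1,K_2$, then for $\iota$ of order $n\le3$,
\[
\|\iota^{\rm sep}\|_3\le CM^{4-2n}\|\iota\|_1,\qquad
\|\iota^{\rm mer}\|_3+\big\|\overline{\iota^{\rm sep}}-\iota^{\rm free}\big\|_3\le C_Mg\|\iota\|_1 .
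\]
\end{Lemma}

\begin{proof}
By \eqref{cap},
\[
e^{\kappa\ca^+(V^+)/K}\le e^{\kappa\ca(V)/(6K)}\prod_be^{\kappa\tilde\sigma(b)/M^2},
\]
and the product is part of the tilt. By \eqref{capstar} and \eqref{shift}, the new reach is at most
\[
\Big(2+M^{-2}\sum_b\sigma(b)\Big)\mathsf R+C_M(1+\ca(V))\,\Xi,
\]
where $\Xi$ is a crude sum. Lemma~\ref{lem-free}(iii) bounds the completion of each list by $CM^2\omega^\flat$, also with the extra factor $M^{-2}\sum_b\sigma(b)$. The term with $\Xi$ contributes at most $C_M\delta$, and we choose $\delta$ to make this at most $1$. An insertion has one free translation, whereas $n$ blocks have $n$, so passing to the new units gives a factor $\Lambda^{-d(n-1)}$. As $M^{2n}\Lambda^{-d(n-1)}\le CM^{4-2n}$, the first bound follows.

If several lists lie in one big block, we delete bonds to separate them, as in Lemma~\ref{lem-loop}. Note that $J(x)(1+\la x\ra)$ and $\Js(x)e^{\kappa|x|/\Lambda}$ are bounded. This costs a factor $C_M$. The order has dropped, so the normalization $g^{1-n}$ gains at least one factor $g$.

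Finally, $1-\prod(1-U)\prod(1-V)\le\sum U+\sum V$. Each term is one more link, and by the same deletion it costs $C_Mg(1+\ca(V))$.
\end{proof}

The variation of $t$ and $c$ gives one more insertion of order one. It is $\nu^+(dB)$ with $V=V_B$, multiplied by $\dot t/t$ times the number of ghosts plus $(k-2)\dot c/c$. Its norm $\|\cdot\|_3$ is at most $C_M(|\dot t|+|\dot c|)$. Our bounds hold uniformly in $\tau$, and also with an extra power of the number of sub-blocks. This justifies differentiating the series term by term. The implicit function theorem and \eqref{jac} then show that $t$ and $c$ are differentiable.

Invisible insertions of order one or two do not contract by Lemma~\ref{lem-embed} alone. For them we use cancellation.

\begin{Proposition}\label{prop-contr}
For large $M$, a normal form for $\nu$ gives a normal form for $\nu^+$ such that
\begin{align}
a_1^+&\le\tfrac14a_1+C_Mga,\label{a1}\\
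a_2^+&\le\tfrac14a_2+C_M\big(|\dot g|/g+a_1+ga\big),\label{a2}\\
a_3^+&\le\tfrac14a_3+C_M\big(a_1+a_2+ga\big),\label{a3}\\
|\dot t|+|\dot c|&\le C_M(a_1+ga).\label{tc}
\end{align}
\end{Proposition}

\begin{proof}
Let $y_n$ be the sum of all new insertions of order $n$. The new normal form is
\[
\iota_1^+=\bar y_1,\qquad\iota_2^+=\overline{y_2+y_1^{\rm op}}\ \text{ (symmetrized)},\qquad\iota_3^+=y_3+(y_2+y_1^{\rm op})^{\rm op},
\]
where $y_3=\iota_3^{\rm sep}$. Given \eqref{tc}, Lemmas~\ref{lem-open} and \ref{lem-embed} imply \eqref{a3}, because $CM^{-2}\le1/4$. They also reduce \eqref{a1} and \eqref{a2} to estimates for the free model, which we now prove.

\emph{Smoothing.} Each bond has a scale $\lambda$, as in the definition of $J$. The largest scale among $n$ bonds is below $\lambda\le\Lambda/2$ with probability at most $e^{-n\lambda^{-\alpha}/C}$. Shifting $\eta_\lambda$ by $y$ changes it by at most $C|y|/\lambda$ in $L^1$. So shifting a chain of $n\ge1$ bonds by $y$ changes it by a fraction at most $C|y|\min(n,M)^{-1/\alpha}$ of its mass.

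Let $H=\sum_{n\ge0}(\Js*\nu_2^s)^{*n}$, and let $\|\cdot\|_\kappa$ be total variation with weight $e^{\kappa|x|/\Lambda}$. The $n$th term of $H$ has weighted mass at most $(1-1/M)^n$. The shift estimate holds with this weight, at the cost of a factor $e^{\kappa|y|/\Lambda}$. As $1/\alpha\ge7/6$, summing over $n$ gives $\|H\|_\kappa\le M$ and
\begin{equation}\label{smooth}
\begin{split}
\|H(\cdot-y)-H\|_\kappa&\le C(1+|y|)e^{\kappa|y|/\Lambda},\\
\|(H*H)(\cdot-y)-H*H\|_\kappa&\le CM^{5/6}(1+|y|)e^{\kappa|y|/\Lambda}.
\end{split}
\end{equation}

\emph{Order one.} In the free model, the law of the external marks depends on $\pi_1$ and $t$ only through the measures $\nu_k^s$, $k\ge2$. We may regard $\dot s$ as the free parameter in place of $\dot t$, since $\dot t=(1-\Phi''(s))\dot s-\dot\Phi'(s)$. Varying $s$ adds $\dot s\,\nu_{k+1}^s$ to the variation of $\nu_k^s$. Varying $c$ has the same effect as adding $(k-2)(\dot c/c)\,\nu_k^s$. Because $|\nu_3^s|=Y+O(1/M)$, there are trial values $\dot s,\dot c/c=O(a_1)$ for which the resulting variations $w_k$ have total mass zero for $k=2$ and $k=3$. The sum $\sum_k10^{-k}|w_k|[e^{\kappa\Delta}]/k!$ is at most $Ca_1$.

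The part of the skeleton beyond an outward mark consists of a chain $H$, followed by an external mark or by a bond to a branching sub-block. The part after the chain has tilted mass $O(M^{-2})$. Recall the prefactor $(Mc^2)^{-1}\asymp M^3$. Then $w_k$ contributes at most $CM^3(C/M)^k|w_k|[e^{\kappa\Delta}]/k!$ to the new norm, and the sum over $k\ge4$ is $O(a_1/M)$.

For $k=3$, moving all three marks to the first one gives zero, since $w_3$ has mass zero. By \eqref{smooth}, the cost of this move is $O(a_1/M)$. For $k=2$, the contribution modulo translation depends only on $H*H*w_2$. Since $w_2$ has mass zero, it is at most
\[
CM^3M^{-4}\|H*H*w_2\|_\kappa\le CM^{-1/6}a_1 .
\]
So the trial values give a variation of norm $O(M^{-1/6}a_1)$.

The true values differ from the trial values by variations of $\mu$ and $\zeta$. By the same power counting, unit variations of $\mu$ and $\zeta$ change $\pi_1^+$ by $O(1)$ in norm. The true variation preserves \eqref{norm}, and the Jacobian in \eqref{jac} is invertible. Hence the required corrections are $O(M^{-1/6}a_1)+O_M(ga)$. This proves \eqref{a1} and \eqref{tc}.

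\emph{Order two.} Let $H_0=\sum_{n\ge0}(J*\nu_2^s)^{*n}$. This has mass $M/\mu$, and $\|H_0(\cdot-y)-H_0\|_1\le C\min(M,1+|y|)$ as above. A sum of $n$ bonds and block displacements has $\frac15$th moment at most $Cn^{1/(5\alpha)}$, because $\frac15<\alpha<1$. So $\int(1+\la x/\Lambda\ra)^2H_0(dx)\le CM$. By the Cauchy--Schwarz inequality and $\Lambda\ge M$,
\begin{equation}\label{smooth0}
\begin{split}
\int(1+\la x/\Lambda\ra)\,|H_0(\cdot-y)-H_0|(dx)&\le C\sqrt{M\min(M,1+|y|)}\,(1+\la y/\Lambda\ra)\\
&\le CM^{9/10}(1+\la y\ra).
\end{split}
\end{equation}

By Lemma~\ref{lem-free}(iii) and this moment bound, the terms of $\iota_2^{\rm free}$ in which a list lies in a skeleton have norm $O(\|\iota_2\|/M)$. In the remaining terms, one mark of each list leads through a chain $H_0$ to the skeleton, and its other marks have weight $s$. Let $w$ be the signed measure of the displacement between these two marks. The remaining terms depend on $\iota_2$ only through $H_0*H_0*w$. What lies beyond each chain has weight $O(M^3M^{-2})$, so their norm is at most
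\[
C\Lambda^{-d}M^2\int(1+\la x/\Lambda\ra)\,|H_0*H_0*w|(dx).
\]
The mass of $w$ is $w_0=-Y^{-2}g(\iota_2)+O(\|\iota_2\|/M)$. The part $w_0\delta_0$ of $w$ contributes $O(|w_0|)$. By \eqref{smooth0}, the part $w-w_0\delta_0$ contributes $O(M^{-1/10}\|\iota_2\|)$. Together with \eqref{dotg}, this proves \eqref{a2}.
\end{proof}

It remains to control $\dot g$. The proof of \eqref{tc}, and the next lemma, apply to every large step size. They use only the admissibility of $\nu$ and not that of $\nu^+$.

\begin{Lemma}\label{lem-dotg}
With a constant $C$ that may depend on $K_1,K_2$ but not on $M$,
\[
\big|\dot g^+-(M^\vep-13\beta g\log M)\,\dot g\big|\le Cg^2a+C_Mg^2(a_1+ga).
\]
\end{Lemma}

\begin{proof}
Substitute $\dot Z_N=\sum_n\iota_n*Z_N$ into the series for $\Phi^+$ and $\U^+$. Count an insertion of order $n$ as $n-1$ links, and a factor $V(b)$ as one link. Expand the other factors up to total rank one for $\Phi^+$, and up to total rank two for $\U^+$. By \eqref{dotpi}, the retained terms are exactly the derivatives of $\Phi_0+\Phi_1$ and $\U_1+\U_2$. The proof of Lemma~\ref{lem-loop} bounds the remainders by $C_Mg^2a$ and $C_Mg^3a$. The same bounds hold for the variation of the remainders with $t$ and $c$, by \eqref{tc}.

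So \eqref{gflow} can be differentiated, with error $O_M(g^3a)$. Its first term has derivative $M^\vep\dot g$. The dependence of $Q$ and $Q_3$ on $\pi_1$ and $t$ contributes at most $C_Mg^2(a_1+|\dot t|)$. What remains is $2Q(\pi_2,\dot\pi_2)+Q_3(\dot\pi_3)$. By Proposition~\ref{prop-loop} and \eqref{dotpi}, this is $-13\beta g\log M\,g(\dot\pi_2)+O(g^2a)$. Now use \eqref{dotg} and \eqref{tc}.
\end{proof}

\begin{Theorem}\label{thm-forget}
Let $M$ be large, then $\vep$ small, and then $L$ large. There are $c_1,C_1>0$ such that, uniformly in $\tau$, the derivative of $\nu^{(j)}$ has a normal form with $a\le C_1e^{-c_1j}$.
\end{Theorem}

\begin{proof}
For $j=0$ we have $a\le C_M$, by Lemmas~\ref{lem-init} and \ref{lem-open}. Each step multiplies $a$ by at most $C_M$. So we may start at $j_0$, from where \eqref{gstar} holds. Put $m=|\dot g|/\vep$ and $a_*=a_1+\delta_1a_2+\delta_2a_3$, where $1\gg\delta_1\gg\delta_2>0$ depend on $M$. Proposition~\ref{prop-contr} and Lemma~\ref{lem-dotg} give a constant $E\ge1$, depending on $M$, such that
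\[
a_*^+\le\tfrac12a_*+Em,\qquad a_1^+\le\tfrac14a_1+E\vep a_*,\qquad m^+\le m+E\vep a_* .
\]
Define
\[
F=\max\Big\{m,\ \frac{a_*}{8E},\ \frac{a_1}{32E^2\vep}\Big\}.
\]
After one step, the last two entries are at most $\frac58F$ and the first is at most $(1+8E^2\vep)F$. So after $N$ steps, for small $\vep$, the last two entries are at most $\frac34F$.

For the first entry we apply Lemma~\ref{lem-dotg} with step size $M_1=M^N$. By \eqref{gstar}, the multiplier $M_1^\vep-13\beta g\log M_1$ lies in $[0,1-\frac12\vep\log M_1]$. Hence
\[
m_{j+N}\le\big(1-\tfrac12\vep N\log M+C_M\vep+C_{M_1}\vep^2\big)F_j,
\]
where $C_M$ does not depend on $N$. Take $N$ large and then $\vep$ small. This gives $F_{j+N}\le(1-\vep)F_j$.
\end{proof}

\section{Proof of Theorems \ref{thm-exp} and \ref{thm-limit}}\label{sec-proof}

All our constants can be chosen uniformly for $M$ in an interval $[\bar M,\bar M^2]$. Put $\bar\Lambda=\bar M^{1/\alpha}$. Every large $r$ equals $r_0\Lambda^j$ for some $j$ and some $\Lambda\in[\bar\Lambda,\bar\Lambda^2]$. So by Lemma~\ref{lem-exact} there are unique $z(r)$ and $c(r)$ for which $\nu^{r,z(r),c(r)}$ is normalized, and this system is admissible.

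Let $\Gamma_k^r$ be the measure of the external marks in self-avoiding trees of blocks of this system, with $k$ external marks, no ghosts, and all bonds of weight $J$. The argument of Lemma~\ref{lem-exact} gives
\begin{equation}\label{Gamma}
\Gamma_k^r=r^{-\alpha}c(r)^{k-2}\,G_{k,z(r)}(r\,\cdot\,).
\end{equation}
Since $\Phi''(0)=1/2$, the free equation $u=f+\Phi'(u)$ has a solution for $f$ in a fixed neighborhood of zero. Hence $|\Gamma_k^r|\le C^kk!$. Along an interpolation, the derivative of $\Gamma_k^r$ is at most $C_ka$ in total variation. To see this, place an insertion in the tree, and delete bonds to separate its lists as in Lemma~\ref{lem-embed}.

Consider the quantities
\begin{equation}\label{list}
\Gamma_k^r,\qquad Y(r),\qquad\log\frac{c(r\Lambda')}{c(r)},\qquad\frac1{c(r)}\log\frac{z(r\Lambda')}{z(r)}\qquad(\bar\Lambda\le\Lambda'\le\bar\Lambda^2).
\end{equation}
The last two are the values of $\log c$ and $t$ in a step of size $\Lambda'$. By \eqref{dotpi} and \eqref{tc}, all four have derivative $O(a)$ along an interpolation. We interpolate between the parameters $(D,L,r_0)$ and $(D',L',\lambda r_0)$, where $\lambda\in[1,2]$ and $L'\in[L,2L]$. By Theorem~\ref{thm-forget}, there is a $c_2>0$ such that the values of \eqref{list} at $(D,L,r)$ and at $(D',L',\lambda r)$ differ by $O(r^{-c_2})$. Taking $D'=D$ and $L'=L$ shows that they converge as $r\to\infty$, with error $O(r^{-c_2})$. The general case shows that the limits do not depend on $D$ or $L$.

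\medskip\noindent\emph{Proof of Theorem~\ref{thm-exp}.}
Put $\phi(x)=\log c(e^x)$ and $x_0=\log\bar\Lambda$. Uniformly in $y\in[x_0,2x_0]$, the increment $\phi(x+y)-\phi(x)$ converges exponentially fast as $x\to\infty$. The case $y=x_0$ gives
\[
\phi(x)=-d_fx+\phi_0(x)+o(1)
\]
for some number $d_f$ and some bounded periodic function $\phi_0$. For every $y\in[x_0,2x_0]$, the increment $\phi_0(x+y)-\phi_0(x)$ is then independent of $x$. It is zero because $\phi_0$ is bounded, so $\phi_0$ is constant. Therefore
\begin{equation}\label{c}
c(r)\sim Ar^{-d_f},
\end{equation}
where $d_f$ depends only on $d$ and $\vep$.

To compute $d_f$, apply \eqref{Yflow} with step size $M_1=M^N$ and let $r\to\infty$. Then $Y^+/Y\to1$ and $c\to M_1^{-d_f/\alpha}$. By \eqref{gstar},
\[
\frac{d_f}\alpha=2-\frac6{13}\,\vep\big(1+O(1/N)\big).
\]
For each large $N$ this holds for all sufficiently small $\vep$. So $\gamma=\alpha/d_f$ satisfies \eqref{gamma}.

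By \eqref{Gamma}, $r^{-\alpha}\chi(z(r))=|\Gamma_2^r|$, which converges to a limit in $[\frac12,\infty)$. Thus $z(r)\to z_c$. Summing the last quantity in \eqref{list} along the sequence $r\bar\Lambda^j$ and using \eqref{c}, we find
\begin{equation}\label{z}
c(r)^{-1}\log\big(z_c/z(r)\big)\to t_*\in(0,\infty),
\end{equation}
where $t_*$ does not depend on $D$ or $L$. Since $\chi$ is increasing, \eqref{c} and \eqref{z} give $\chi(z)\sim A_1(z_c-z)^{-\gamma}$.

Finally, $\chi=z\rho'$ and $\gamma<1$. So $\rho(z_c)<\infty$, and $1-\rho(z)/\rho(z_c)$ is asymptotic to a constant times $(1-z/z_c)^{1-\gamma}$. Karamata's Tauberian theorem \cite[Section XIII.5]{Fel}, applied to the decreasing sequence $\prob(|T|>n)$, gives the cluster tail. \qed

\medskip\noindent\emph{Proof of Theorem~\ref{thm-limit}.}
The mass $|\nu_2^{r,z,c}|$ is continuous in $(r,z)$ for $z<z_c$ and strictly increasing in $z$. So $z(r)$ is continuous, and every $z$ close to $z_c$ equals $z(r)$ for some $r=r(z)$. Part (a) now follows from \eqref{Gamma}, \eqref{c}, \eqref{z} and the convergence of $\Gamma_k^r$.

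For (b), put
\[
\X_r=c(r)\sum_i\delta_{x_i/r},\qquad\Pi_r=r^{-\alpha}|T|\,W_{z(r)} .
\]
The $n$th moment measure of $\X_r$ under $\Pi_r$ is a marginal of $\Gamma_{n+2}^r$. So all moment measures converge, and the $n$th one has mass at most $C^{n+2}(n+2)!$. Convergence of the first moment measure gives tightness. The factorial bound shows that the moment measures determine any subsequential limit; see the proof of \cite[Theorem 2.6]{HP}. Thus the image of $\Pi_r$ under $\X_r$ converges weakly, to a limit that does not depend on $D$ or $L$.

Take $r=(An)^{1/d_f}$, so that $nc(r)\to1$. By \eqref{z}, the density of $\prob$ with respect to $\Pi_r$ is proportional to
\[
\X_r(\R^d)^{-1}\exp\big((t_*+o(1))\,\X_r(\R^d)\big).
\]
Its limit is bounded and continuous on $\{\frac12\le\X_r(\R^d)\le y\}$ for every $y$. By Theorem~\ref{thm-exp}, the limiting law of the total mass has no atoms in $(0,\infty)$, and $\prob(|T|\ge yn\mid|T|\ge n)\to y^{\gamma-1}$. Letting $y\to\infty$ proves the convergence in (b), with $A_4=A^{1/d_f}$.

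Chains of two blocks contribute to $\Gamma_2^r$ a measure with bounded density and mass at least $\frac14-Cg$. So the limit of $\Pi_r$ gives positive weight to non-zero measures that are not concentrated at the origin. Replacing $r$ by a constant multiple of $r$ only dilates $\X_r$ and rescales its mass, so this also holds among measures of mass at least $1$. Hence $\X$ is not almost surely concentrated at the origin. \qed

\end{document}
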